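\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\Met}{\mathcal{M}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\ff}{\mathfrak{f}}

\begin{document}

\title[Complexity of minimal systems]{Complexity of minimal systems: Conjugacy is a complete orbit equivalence relation}
\author{Claude}
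\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topological conjugacy of minimal homeomorphisms of compact metrizable spaces is a complete orbit equivalence relation. This holds already for uniquely ergodic minimal homeomorphisms of zero entropy on one-dimensional spaces, and dimension one is optimal. The same systems show that every orbit equivalence relation reduces to flip conjugacy and to topological orbit equivalence of minimal systems. The proof passes through two orbit pseudometrics in the sense of C\'uth, Doucha and Kurka. Finite distance in the first one produces homeomorphisms of curves, and distance zero in the second one produces conjugacies.
\end{abstract}
\maketitle

\section*{Introduction}
Many classification problems can be presented as equivalence relations on standard Borel spaces, and Borel reductions then tell which of two problems is harder; see \cite{gao}. Among the relations induced by Borel actions of Polish groups there is a hardest one, and any relation bi-reducible with it is called a \emph{complete orbit equivalence relation}. Isometry of Polish metric spaces (\cite{GaoKe,Cle}) and homeomorphism of compact metrizable spaces (\cite{Zie}) are of this kind.

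For topological dynamical systems, the exact complexity of conjugacy is known in several cases. On the Cantor set it equals that of graph isomorphism (\cite{CaGao}). On the Hilbert cube conjugacy is a complete orbit equivalence relation (\cite{BV}), even for Devaney chaotic homeomorphisms (\cite{Vej}). Less has been known about \emph{minimal} systems, those in which every orbit is dense. Deka, Garc\'ia-Ramos, Kasprzak, Kunde and Kwietniak \cite{Deka} proved that conjugacy of Cantor minimal systems is not Borel. Li and Peng \cite{LiPeng} showed that pointed minimal systems are not classifiable by countable structures, and Peng \cite{Peng} showed the same for minimal homeomorphisms of the torus. Whether conjugacy of minimal systems is a complete orbit equivalence relation is recorded as an open problem in \cite{Peng}. We show that it is.
\medskip

The difficulty is that an automorphism of a minimal system which fixes a point is the identity. So the symmetries of a metric space or of a compactum cannot simply be carried along by the construction. Our way around this can be stated in the language of C\'uth, Doucha and Kurka \cite{CDK}. They replace the orbit equivalence relation of a group action by an \emph{orbit pseudometric}, which measures how closely two objects can be matched by an element of the group. We take over this point of view, and two of our devices resemble theirs. One is to turn a correspondence into a permutation by repeating points, which they do for the Gromov--Hausdorff distance. The other is to reach an exact conclusion through a summable sequence of corrections, which they do in their theorem on $E_1$. We repeat points only finitely often, with geometrically growing multiplicities. As a result, a homeomorphism can be imitated asymptotically by an element of a fixed \emph{compact} group, and a compact group can act freely on a minimal system.
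\medskip

Our main result is the following.

\begin{thmx}\label{thm:A}
One can assign in a Borel way to every infinite Polish metric space $M$ a minimal, uniquely ergodic system $(X_M,T_M)$ of zero entropy, with $\dim X_M=1$, so that the following are equivalent:
\begin{enumerate}
\item $M$ and $N$ are isometric;
\item $(X_M,T_M)$ and $(X_N,T_N)$ are conjugate;
\item $X_M$ and $X_N$ are homeomorphic.
\end{enumerate}
In particular, conjugacy of minimal systems is a complete orbit equivalence relation (see Theorem~\ref{thm:main}).
\end{thmx}

The dimension cannot be lowered. Conjugacy of zero-dimensional systems is classifiable by countable structures, and a complete orbit equivalence relation is not (\cite{Hjo}). Flip conjugacy and topological orbit equivalence lie between (2) and (3), so every orbit equivalence relation reduces to them as well. A version for connected spaces is given in Corollary~\ref{cor:connected}.

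Theorem~\ref{thm:A} combines two independent statements. A \emph{filtered continuum} is a continuum together with a continuous increasing path of closed subsets that starts at a point and ends at the whole space.

\begin{thmx}
Every filtered continuum $L$ can be inserted, in a Borel way, into a fixed zero-dimensional minimal system. The nondegenerate components of the resulting minimal system are copies of $L$, and isomorphic filtered continua give conjugate systems (see Theorem~\ref{thm:insert}).
\end{thmx}

\begin{thmx}
One can assign in a Borel way to every infinite Polish metric space a one-dimensional filtered continuum, so that isometric spaces give isomorphic filtered continua and non-isometric spaces give non-homeomorphic ones (see Theorem~\ref{thm:curves}).
\end{thmx}

The last theorem implies that homeomorphism of one-dimensional continua is a complete orbit equivalence relation. For earlier results on finite-dimensional continua see Chang and Gao \cite{ChGao}, and for related problems on homeomorphism groups see \cite{HV}.

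Several other ingredients have predecessors. Laskowski and Ulrich \cite{LU} imitate permutations of $\Nat$ asymptotically by a product of finite symmetric groups. Our base system is a generalized Morse system (cf.\ \cite{Keane}), and the insertion is a semicocycle extension (cf.\ \cite{DD}). The amalgamation in Section~\ref{section:curves} is modelled on gated amalgams of median graphs (see \cite{BC}). The hairs attached there come from the description of complete Erd\H os space as the set of endpoints of the Lelek fan (\cite{KOT}).
\bigskip

Section~\ref{section:prelim} fixes the notation. In Section~\ref{section:samples} we compute an orbit pseudometric of a product of finite symmetric groups. In Section~\ref{section:minimal} we construct the minimal systems, which already solves the problem if no bound on the dimension is required. Section~\ref{section:curves} deals with curves and completes the proof of Theorem~\ref{thm:A}. Section~\ref{section:problems} lists some questions.

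\section{Orbit pseudometrics and codings}\label{section:prelim}

\begin{defin}[\cite{CDK}]
Let a Polish group $G$ act in a Borel way on a standard Borel space $P$, preserving an analytic pseudometric $\delta:P^2\to[0,\infty]$. The associated \emph{orbit pseudometric} is
\[
\rho_{G,\delta}(x,y)=\inf\{\delta(gx,y): g\in G\}.
\]
\end{defin}

We denote by $Q$ the Hilbert cube with a fixed compatible metric $d_Q$, and by $K(Q)$ the space of its nonempty compact subsets with the Hausdorff metric $\rho_H$. A \emph{system} is a compact metrizable space with a homeomorphism. Every system is conjugate to the shift on a closed invariant subset of $Q^\Int$, and we code systems by these elements of $K(Q^\Int)$. As in \cite{CDK}, $\Met$ is the space of metrics on $\Nat$, and $M_d$ is the completion of $(\Nat,d)$. We use the following known facts.

\begin{fact}\label{fact:known}
\begin{enumerate}
\item Isometry of the spaces $M_d$, $d\in\Met$, is a complete orbit equivalence relation \textup{(\cite{GaoKe,Cle})}, and so is homeomorphism on $K(Q)$ \textup{(\cite{Zie})}.
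\item Conjugacy of systems is Borel reducible to an orbit equivalence relation. This is a special case of the corresponding result for compact metrizable structures \textup{(\cite{RZ})}.
\item If $P$ is standard Borel, $Z$ is Polish and $A\subseteq P\times Z$ is Borel with nonempty compact sections, then $x\mapsto A_x$ is a Borel map into $K(Z)$ \textup{(\cite[Theorem 28.8]{Ke})}.
\end{enumerate}
\end{fact}

\begin{defin}
A \emph{filtered continuum} is a continuous map $\bL:[0,1]\to K(Q)$, $t\mapsto L_t$, such that $L_s\subseteq L_t$ for $s\le t$ and $L_0$ is a singleton. We write $L=L_1$. An \emph{isomorphism} from $\bL$ to $\bL'$ is a homeomorphism $h:L\to L'$ with $h(L_t)=L'_t$ for all $t$.
\end{defin}

Filtered continua form a closed subset of $C([0,1],K(Q))$. The space $L$ is indeed connected: if $U$ is a clopen subset of $L$ containing $L_0$, then $\{t: L_t\subseteq U\}$ is clopen in $[0,1]$.

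\section{An orbit pseudometric of a compact group}\label{section:samples}

For each $n\ge1$ fix a $1/n$-dense list $q^n_1,\dots,q^n_{m_n}$ in $Q$ with $m_n\ge3$, and put
\[
\Omega_n=\big\{(n,j,i,k): 0\le j\le n,\ 1\le i\le m_n,\ 1\le k\le m_n^{\,n-j}\big\},\qquad \Omega=\bigcup_n\Omega_n .
\]
We call $j$ the \emph{level} of $(n,j,i,k)$. The compact group
\[
G=\prod_{n}\Sym(\Omega_n)
\]
acts on $\Omega$, and hence on $Q^\Omega$. It preserves the Borel pseudometric
\[
\delta(\varphi,\psi)=\limsup_{n\to\infty}\ \max_{\omega\in\Omega_n}d_Q(\varphi(\omega),\psi(\omega)).
\]
The infimum defining $\rho_{G,\delta}$ is attained, because an optimal permutation can be chosen in each $\Omega_n$ separately.

\begin{defin}
A map $\varphi:\Omega\to Q$ is a \emph{sample} of a filtered continuum $\bL$ if $\varphi(n,j,i,k)$ is a point $\varphi(n,j,i)\in L_{j/n}$ which does not depend on $k$, and
\[
\lim_{n\to\infty}\ \max_{0\le j\le n}\rho_H\big(\{\varphi(n,j,i): i\le m_n\},L_{j/n}\big)=0.
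\]
\end{defin}

A sample $\varphi_\bL$ can be chosen as a Borel function of $\bL$. Using the Kuratowski--Ryll-Nardzewski selectors, pick $\varphi_\bL(n,j,i)\in L_{j/n}$ at distance less than $\dist(q^n_i,L_{j/n})+1/n$ from $q^n_i$. These points are $3/n$-dense in $L_{j/n}$.

\begin{prop}\label{prop:match}
If $\varphi$ and $\psi$ are samples of $\bL$ and $\bL'$, respectively, then
\[
\rho_{G,\delta}(\varphi,\psi)=\sup_{t\in[0,1]}\rho_H(L_t,L'_t).
\]
\end{prop}
\begin{proof}
Denote the right-hand side by $r$. Choose $\varepsilon_n\to0$ which bounds, for both filtered continua and all $j$, the Hausdorff distances in the definition of a sample and the Hausdorff distances between the sets with indices $(j-1)/n$ and $j/n$.

Fix $n$ and write $m=m_n$. We match a copy of $\Omega_n$ carrying $\varphi$ with a copy carrying $\psi$, in stages $j=n,n-1,\dots,1$. Before stage $j$, all elements of levels above $j$ are matched and no element of level below $j$ is.

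Let $\omega$ be an unmatched element of level $j$ in the first copy. Since $\varphi(\omega)\in L_{j/n}$, there is $i$ with
\[
d_Q(\varphi(\omega),\psi(n,j-1,i))\le r+2\varepsilon_n .
\]
We match $\omega$ with an unused element $(n,j-1,i,k)$ of the second copy. One is always available, because there are $m^{n-j+1}$ values of $k$ and level $j$ has only $m^{n-j+1}$ elements in all. In the same way we match the unmatched elements of level $j$ in the second copy with elements of level $j-1$ in the first.

After the last stage, the two copies have equally many unmatched elements, all of level $0$. Their values are the points of $L_0$ and $L'_0$, which are at distance at most $r$, and we match them arbitrarily. Doing this for every $n$ gives $\rho_{G,\delta}(\varphi,\psi)\le r$.

For the converse, consider any matching of the two copies of $\Omega_n$ in which matched values are at distance at most $c$. The levels $j+2,\dots,n$ together have at most $2m^{n-j-1}<m^{n-j}$ elements. So for each $i$, some $(n,j,i,k)$ is matched with an element of level at most $j+1$. Hence, for $j<n$, the set $L_{j/n}$ lies within $c+\varepsilon_n$ of $L'_{(j+1)/n}$, and symmetrically. Letting $n\to\infty$ and $j/n\to t$, we obtain $\rho_H(L_t,L'_t)\le\rho_{G,\delta}(\varphi,\psi)$.
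\end{proof}

In the terminology of \cite{CDK}, the map $\bL\mapsto\varphi_\bL$ is thus a Borel-isometric reduction of the uniform metric to $\rho_{G,\delta}$. We need the following consequence.

\begin{cor}\label{cor:match}
If $h$ is an isomorphism from $\bL$ to $\bL'$, then there is $g\in G$ with
\[
\lim_{n\to\infty}\ \max_{\omega\in\Omega_n}d_Q\big(h(\varphi_\bL(\omega)),\varphi_{\bL'}(g\omega)\big)=0.
\]
\end{cor}
\begin{proof}
By uniform continuity, $h\circ\varphi_\bL$ is a sample of $\bL'$. So its $\rho_{G,\delta}$-distance from $\varphi_{\bL'}$ is zero, and this distance is attained.
\end{proof}

\section{Minimal systems with prescribed components}\label{section:minimal}

\subsection{The base system}
Let $S$ be the shift on the zero-dimensional space $G^\Int$. The group $G$ acts on $G^\Int$ by $(gb)(j)=g\,b(j)$. This action is continuous and free, and it commutes with $S$.

\begin{lemma}\label{lem:base}
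There are a closed set $B\subseteq G^\Int$ invariant under $S$ and $G$, a nonempty closed $G$-invariant set $F\subseteq B$, and a locally constant $G$-equivariant map $\pi:B\setminus F\to\Omega$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(B,S)$ is minimal, uniquely ergodic and has zero entropy;
\item the sets $S^jF$, $j\in\Int$, are pairwise disjoint and nowhere dense;
\item each $\pi^{-1}(\Omega_n)$ is closed in $B$;
\item for every $b\in F$ and every choice of $\alpha_n\in\Omega_n$ there are $b_n\to b$ with $\pi(b_n)=\alpha_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{First step: the system.} Write $G=G_n\times N_n$, where $G_n=\prod_{k\le n}\Sym(\Omega_k)$ and $N_n=\prod_{k>n}\Sym(\Omega_k)$. We define words $u_n$ over the alphabet $G$. Let $u_0$ consist of the single letter $1_G$. Let $u_n$ be the concatenation, in some order, of the \emph{double blocks}
\[
(au_{n-1})(a'u_{n-1}),\qquad (a,a')\in G_n^2 .
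\]
Let $B_n$ be the set of two-sided concatenations, in any position, of words from $Gu_n$. These sets are nonempty, compact, decreasing and invariant under $S$ and $G$. Put $B=\bigcap_nB_n$.

Modulo $N_n$, every word $gu_n$ consists of the same double blocks as $u_n$, possibly in another order. Moreover, every concatenation of two words from $Gu_{n-1}$ agrees modulo $N_n$ with one of these double blocks. So any word of length at most $|u_{n-1}|$ which occurs in some point of $B$ occurs, modulo $N_n$, in every point of $B$. This gives minimality.

Next let $f$ be a real function depending only on $l$ consecutive coordinates modulo $N_k$, and let $n\ge k$. The sum of the values of $f$ over those windows in $gu_n$ which lie inside one double block does not depend on $g$. Hence there is a constant from which all long Birkhoff averages of $f$ on $B$ differ by at most $\|f\|_\infty\, l/|u_{n-1}|+o(1)$, uniformly on $B$. As $n$ is arbitrary, the averages converge uniformly to a constant. Such functions are dense in $C(B)$, so the system is uniquely ergodic.

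Finally, modulo $N_k$ at most $|u_n||G_k|^2$ words of length $|u_n|$ occur in $B$. So $(B,S)$ is an inverse limit of subshifts of zero entropy. This proves (i).

\medskip
\noindent\emph{Second step: the set $F$.} Let $F$ be any $G$-orbit in $B$. Suppose that $S^jb=gb$ for some $b\in B$, $g\in G$ and $j\ne0$. By minimality, $S^j=g$ on $B$, so the powers of $S$ are equicontinuous. Then $(B,S)$ is a minimal rotation of a compact abelian group, and its automorphism group is abelian. This is impossible, since $G$ is non-abelian and acts freely. So the sets $S^jF$ are pairwise disjoint. By minimality they have empty interior, and (ii) holds.

\medskip
\noindent\emph{Third step: the map $\pi$.} The $G$-saturation of a clopen set is clopen, and $F$ is not open. So there are $G$-invariant clopen sets $B=U_1\supsetneq U_2\supsetneq\cdots$ with intersection $F$. Fix $\omega_n\in\Omega_n$ and put
\[
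\pi(b)=b(0)\,\omega_n\qquad\text{for } b\in U_n\setminus U_{n+1}.
\]
This map is locally constant and equivariant, and it satisfies (iii).

To check (iv), use a $G$-invariant compatible metric on $B$ and pick $c_n\in U_n\setminus U_{n+1}$. Then $\dist(c_n,F)\to0$, and since $F=Gb$ there are $g_n\in G$ with $g_nc_n\to b$. Choose $s_n\in\Sym(\Omega_n)\subseteq G$ with $s_n\pi(g_nc_n)=\alpha_n$. As $s_n\to1_G$, the points $b_n=s_ng_nc_n$ are as required.
\end{proof}

\subsection{The insertion}

\begin{thm}\label{thm:insert}
There is a Borel map $\bL\mapsto(X_\bL,T_\bL)$ from filtered continua to systems with the following properties.
\begin{enumerate}
\item $(X_\bL,T_\bL)$ is minimal, uniquely ergodic and has zero entropy.
\item Each component of $X_\bL$ is a point or is homeomorphic to $L$, and the latter case occurs. Moreover, $\dim X_\bL=\dim L$.
\item If $\bL$ and $\bL'$ are isomorphic, then the two systems are conjugate.
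\end{enumerate}
\end{thm}
\begin{proof}
Write $\varphi=\varphi_\bL$ and put
\[
X_\bL=\big\{(b,x)\in B\times L^\Int: x_j=\varphi(\pi(S^jb))\text{ whenever }S^jb\notin F\big\}.
\]
This set is closed, because $F$ is closed and $\pi$ is locally constant. Let $T_\bL$ be the shift in both coordinates. After embedding $G\times Q$ into $Q$, we may regard $X_\bL$ as a closed invariant subset of $Q^\Int$. It depends on $\bL$ in a Borel way by Fact~\ref{fact:known}(3).

Let $B_*=B\setminus\bigcup_jS^jF$, which is dense in $B$ by (ii) and the Baire category theorem. The fibre of $X_\bL$ over a point of $B_*$ is a singleton. Any other $b$ satisfies $S^jb\in F$ for exactly one $j$, and the coordinate $x_j$ identifies the fibre over $b$ with $L$. Since $B$ is zero-dimensional and $L$ is connected, the fibres are the components. The Hurewicz theorem on dimension-lowering maps (\cite[Theorem VI 7]{HW}) gives $\dim X_\bL\le\dim B+\dim L=\dim L$. This proves (2).

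We claim that the points over $B_*$ are dense in $X_\bL$. By shifting, it suffices to approximate a point $(b,x)$ with $b\in F$. Choose $\alpha_n\in\Omega_n$ with $\varphi(\alpha_n)\to x_0$, and take $b_n\to b$ as in (iv). Since $\pi$ is locally constant, we may move $b_n$ slightly and assume $b_n\in B_*$. The points over $b_n$ converge to $(b,x)$: in coordinate $0$ by the choice of $\alpha_n$, and in coordinates $j\ne0$ because $S^jb\notin F$.

A nonempty closed invariant subset of $X_\bL$ projects onto $B$. So it contains every point over $B_*$, and by the claim it equals $X_\bL$. Thus the system is minimal. By (ii), the invariant measure of $(B,S)$ is carried by $B_*$. It therefore has exactly one lift, and the projection is a measure isomorphism. Together with the variational principle, this proves (1).

For (3), let $h$ be an isomorphism from $\bL$ to $\bL'$, let $\varphi'=\varphi_{\bL'}$, and take $g$ from Corollary~\ref{cor:match}. Define $\Phi(b,x)=(gb,x')$, where
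\[
x'_j=\begin{cases}\varphi'(g\,\pi(S^jb)) & \text{if } S^jb\notin F,\\ h(x_j) & \text{if } S^jb\in F.\end{cases}
\]
The set $F$ is $G$-invariant and $\pi$ is equivariant. So $\Phi$ maps the fibre of $X_\bL$ over $b$ bijectively onto the fibre of $X_{\bL'}$ over $gb$. It also commutes with the shifts.

It remains to see that each $x'_j$ is a continuous function of $(b,x)$. Near a point with $S^jb\notin F$ it is constant. Suppose that $(b^k,x^k)\to(b,x)$ and $S^jb\in F$. If $S^jb^k\in F$, then $(x^k)'_j=h(x^k_j)$. For the other $k$, the element $\pi(S^jb^k)$ lies in some $\Omega_{n_k}$, and $n_k\to\infty$ by (iii). So $d_Q((x^k)'_j,h(x^k_j))\to0$ by the choice of $g$. In either case $(x^k)'_j\to h(x_j)=x'_j$.
\end{proof}

\begin{cor}\label{cor:general}
Conjugacy of minimal systems is a complete orbit equivalence relation.
\end{cor}
\begin{proof}
By Fact~\ref{fact:known}, it suffices to reduce homeomorphism on $K(Q)$ to it. Given $K$, choose in a Borel way a sequence $(a_n)$ in $K$ all of whose tails are dense, and put
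\[
\widehat K=(K\times\{0\})\cup\{(a_n,1/n): n\ge1\}.
\]
Let $L$ be the cone over $\widehat K$, and let $L_t$ consist of the points of height at most $t$, the apex having height $0$. We place all these cones in $Q$ by a fixed embedding of the cone over $Q\times[0,1]$.

If $h:K\to K'$ is a homeomorphism, a back-and-forth argument gives a permutation $\tau$ of the indices with $d_Q(h(a_n),a'_{\tau(n)})\to0$. So $h$ extends to a homeomorphism $\widehat K\to\widehat{K'}$, and the filtered cones are isomorphic. Hence the systems given by Theorem~\ref{thm:insert} are conjugate.

Conversely, conjugate systems have homeomorphic cones, by Theorem~\ref{thm:insert}(2). Consider the points of $L$ having a neighbourhood homeomorphic to $[0,1)$ in which they correspond to $0$. They are exactly the points of height $1$ over the isolated points $(a_n,1/n)$. Indeed, $L$ branches at the apex, and it is not locally connected at the other points over $K\times\{0\}$. The accumulation points of this set form a copy of $K$. So $L$ determines $K$.
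\end{proof}

\section{Polish metric spaces and curves}\label{section:curves}

We first describe a Polish metric space by a countable structure together with a subset of $\Nat$ which is determined only up to an error of finite weight. Then we turn this description into a curve. If $w$ is a positive function on a set $W$ and $A\subseteq W$, we write $w(A)=\sum_{i\in A}w(i)$.

\subsection{Charts}
Let $(D,d)$ be a countable metric space.

\begin{defin}
A \emph{frame} is a tuple $\ff=(W,w,Y,\Lambda)$, where $W$ is a finite set of \emph{walls}, $w:W\to\Rat^+$, $Y$ is a nonempty family of subsets of $W$, and $\Lambda$ is a finite set of \emph{labels}. A label is a pair $(A,I)$, where $\emptyset\ne A\subseteq W$ and $I$ is an open interval with rational endpoints.

A \emph{chart over $D$} is a frame together with a map $p:Y\to D$ such that, for distinct $y,z\in Y$,
\begin{enumerate}[label=(C\arabic*)]
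\item $d(p(y),p(z))<w(y\sd z)$;
\item $d(p(y),p(z))\in I$ whenever $(y\sd z,I)\in\Lambda$.
\end{enumerate}

An \emph{embedding} of $\ff$ into $\ff'$ is a pair $e=(\tau_e,E_e)$, where $\tau_e:W\to W'$ is a weight-preserving injection and $E_e\subseteq W'$. Writing $e(y)=\tau_e(y)\sd E_e$, we require that
\begin{enumerate}[label=(E\arabic*)]
\item $e(Y)\subseteq Y'$;
\item $\tau_e^{-1}(y'\sd E_e)\in Y$ for every $y'\in Y'$;
\item for $A\subseteq W$, we have $(A,I)\in\Lambda$ if and only if $(\tau_e(A),I)\in\Lambda'$.
\end{enumerate}
For an embedding of charts we also require $p'\circ e=p$. If $\tau_e$ is an inclusion and $E_e=\emptyset$, we speak of an \emph{extension}.
\end{defin}

Embeddings are composed by the rule $f\circ e=(\tau_f\tau_e,\ \tau_f(E_e)\sd E_f)$. Replacing each $y\in Y$ by $y\sd E$, for a fixed $E\subseteq W$, gives an isomorphic chart. We call this operation \emph{flipping}.

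\begin{lemma}\label{lem:amalg}
If $e_1:C\to C_1$ and $e_2:C\to C_2$ are embeddings of charts, then there are an extension $C_3$ of $C_1$ and an embedding $f:C_2\to C_3$ with $f\circ e_2=e_1$.
\end{lemma}
\begin{proof}
By renaming walls and flipping in $C$ and $C_2$, we may assume that $W=W_1\cap W_2$, that $C_2$ is an extension of $C$, and that $e_1(y)=y\cup E$ with $E\subseteq W_1\setminus W$. Let $\tau_f$ be the inclusion and $E_f=E$, and put
\[
W_3=W_1\cup W_2,\qquad Y_3=Y_1\cup f(Y_2),\qquad \Lambda_3=\Lambda_1\cup\Lambda_2 .
\]
Condition (E2) for $e_1$ and $e_2$ gives $Y_1\cap f(Y_2)=e_1(Y)$. So $p_1$ and $p_2$ combine to a map $p_3$ on $Y_3$, and the weights combine as well. The same condition gives $f(z)\cap W_1=(z\cap W)\cup E\in Y_1$ for $z\in Y_2$, and $y\cap W_2=y\cap W\in Y_2$ for $y\in Y_1$. This is (E2) for the two maps into $C_3$. Condition (E3) for them follows from (E3) for $e_1$ and $e_2$.

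Consequently, (C1) and (C2) hold for pairs in $Y_1$ and for pairs in $f(Y_2)$. Any other pair has the form $y\in Y_1\setminus f(Y_2)$ and $f(z)\notin Y_1$, where $z\in Y_2$. Then $y\setminus W\ne E$ and $z\not\subseteq W$. So $y\sd f(z)$ meets both $W_1\setminus W$ and $W_2\setminus W$, and it carries no label. Finally, put $c=z\cap W$. The set $y\sd f(z)$ is the disjoint union of $y\sd f(c)$ and the nonempty set $z\sd c$. Thus (C1) follows from the triangle inequality through $p_3(f(c))$.
\end{proof}

Now let $d\in\Met$ and $D=(\Nat,d)$. Let $C_0$ be the chart without walls in which $p(\emptyset)=1$. We construct successive extensions $C_0,C_1,\dots$, where $C_n=(W_n,w,Y_n,\Lambda_n,p)$ and $W_n$ is an initial segment of $\Nat$, such that
\begin{equation}\tag{$*$}
\parbox{0.84\textwidth}{for all embeddings of charts $e:C\to C_n$ and $f:C\to C'$, there are $m\ge n$ and an embedding $f':C'\to C_m$ with $f'\circ f=e$.}
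\end{equation}
Up to renaming walls, there are countably many candidates for $(n,C,C',e,f)$. We list them, independently of $d$, with infinite repetition. At step $k$ we examine the $k$th candidate. If $n\le k$ and it really consists of charts and embeddings, we obtain $C_{k+1}$ from Lemma~\ref{lem:amalg}, numbering the new walls in a fixed way. Otherwise we put $C_{k+1}=C_k$. Each step is decided by finitely many strict inequalities for values of $d$, so the sequence is a Borel function of $d$.

By $(*)$ we have $\bigcup_nW_n=\Nat$. Put $\Lambda=\bigcup_n\Lambda_n$, $Y_\infty=\bigcup_nY_n$, and
\[
\oY=\{y\subseteq\Nat: y\cap W_n\in Y_n\text{ for all }n\},\qquad \oY_{\!f}=\{y\in\oY: w(y)<\infty\}.
\]
The set $\oY$ is closed in $2^\Nat$, and $\emptyset\in Y_\infty\subseteq\oY_{\!f}$ by (E2). Give $\oY_{\!f}$ the metric $w(y\sd z)$. Then $y\cap W_n\to y$ for every $y\in\oY_{\!f}$. By (C1), $p$ extends to a $1$-Lipschitz map $p:\oY_{\!f}\to M_d$. Its range contains $D$, as one sees by applying $(*)$ to extensions of $C_0$ with one heavy wall and two points. Passing to the limit along $y\cap W_n$ and $z\cap W_n$ in (C2), we get
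\begin{equation}\label{eq:label}
y,z\in\oY_{\!f},\ (y\sd z,I)\in\Lambda\quad\Longrightarrow\quad d(p(y),p(z))\in\overline I .
\end{equation}

\subsection{Finite distance and isometry}
We mark by primes the objects built from another metric $d'\in\Met$.

\begin{defin}
A \emph{congruence} from $d$ to $d'$ is a pair $(\sigma,E)$, where $E\subseteq\Nat$ and $\sigma$ is a permutation of $\Nat$ carrying $w$ to $w'$ and $\Lambda$ to $\Lambda'$, such that $y\mapsto\sigma(y)\sd E$ maps $\oY$ onto $\oY'$. We put
\[
\rho(d,d')=\inf\{w'(E): (\sigma,E)\text{ is a congruence from $d$ to $d'$}\}\in[0,\infty].
\]
\end{defin}

This is an orbit pseudometric for the action of the permutation group of $\Nat$ on triples $(w,\Lambda,\oY)$. The underlying distance between two triples is the infimum of the weights of the sets whose flipping takes one to the other.

\begin{prop}\label{prop:finite}
The spaces $M_d$ and $M_{d'}$ are isometric if and only if $\rho(d,d')<\infty$.
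\end{prop}
\begin{proof}
\emph{First step: finite distance gives an isometry.} Let $(\sigma,E)$ be a congruence with $w'(E)<\infty$. Then $\theta(y)=\sigma(y)\sd E$ is an isometry of $\oY_{\!f}$ onto $\oY'_{\!f}$.

Fix $y,z\in Y_n$ and $\varepsilon>0$. Extend $C_n$ by a wall $a$ of weight less than $\varepsilon$, by the point $y\cup\{a\}$ with value $p(y)$, and by the label $((y\sd z)\cup\{a\},I)$. Here $I$ has length less than $\varepsilon$ and contains $d(p(y),p(z))$. This is a chart, because the new label applies only to the pair $y\cup\{a\}$, $z$. By $(*)$ there is $\hat y\in Y_\infty$ with $w(\hat y\sd y)<\varepsilon$ and $(\hat y\sd z,I)\in\Lambda$. Then $(\theta\hat y\sd\theta z,I)\in\Lambda'$, and \eqref{eq:label} for $d'$ gives
\[
\big|d'(p'(\theta y),p'(\theta z))-d(p(y),p(z))\big|\le2\varepsilon .
\]
So the two distances agree for $y,z\in Y_\infty$, and by continuity for $y,z\in\oY_{\!f}$. Thus $p(y)\mapsto p'(\theta y)$ is a well-defined isometry between dense subsets of $M_d$ and $M_{d'}$, and it extends to the whole spaces.

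\medskip
\noindent\emph{Second step: one move of a back-and-forth construction.} Now suppose that $D$ and $D'$ are dense subsets of the same metric space $(M,d)$. For $\varepsilon\in\Rat^+$, an \emph{$\varepsilon$-pairing} consists of a frame $\ff$, charts $(\ff,r)$ over $D$ and $(\ff,r')$ over $D'$ with $d(r(y),r'(y))<\varepsilon$ for all $y$, and embeddings $e:(\ff,r)\to C_n$ and $e':(\ff,r')\to C'_{n'}$.

Given such a pairing, $m\ge n$ and $\varepsilon_1\in\Rat^+$, we construct an $\varepsilon_1$-pairing $(\ff_1,r_1,r'_1,e_1,e'_1)$ and a frame embedding $\iota:\ff\to\ff_1$. The range of $\tau_{e_1}$ will be $W_m$, and we shall have
\begin{equation}\label{eq:move}
e_1\circ\iota=e,\qquad e'_1\circ\iota=(\tau_{e'},\ E_{e'}\sd\{a'\}),
\end{equation}
where $a'$ is a wall of weight $\varepsilon$ outside the range of $\tau_{e'}$.

Let $(\ff_1,r_1)=C_m$, let $e_1$ be the identity and let $\iota=e$. Conditions (C1) and (C2) are open and $D'$ is dense. So there is a chart $(\ff_1,r'_1)$ over $D'$ with $r'_1$ as close to $r_1$ as we wish. We make it $\varepsilon_1$-close, and so close that $d(r'(y),r'_1(\iota y))<\varepsilon$ for all points $y$ of $\ff$.

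Let $P$ be the extension of $(\ff,r')$ by one wall $a$ of weight $\varepsilon$ and by all the points $y\cup\{a\}$, with values $r'_1(\iota y)$. No labels are added. The triangle inequality shows that $P$ is a chart over $D'$. By $(*)$, $e'$ extends to an embedding $f$ of $P$ into some $C'_{m'}$. Put $a'=\tau_f(a)$.

The chart $(\ff,r'_1\circ\iota)$ embeds into $P$ by $y\mapsto y\cup\{a\}$. Composing with $f$, we get its embedding $(\tau_{e'},E_{e'}\sd\{a'\})$ into $C'_{m'}$. The same chart embeds into $(\ff_1,r'_1)$ by $\iota$. A second application of $(*)$ gives $e'_1$ satisfying \eqref{eq:move}.

\medskip
\noindent\emph{Third step: the limit.} Start with the $\varepsilon_0$-pairing of $C_0$ and $C'_0$, for a large enough $\varepsilon_0$. Apply the second step and its mirror image alternately, with $\varepsilon_k=2^{-k}$ for $k\ge1$ and with $m\ge k$. We get pairings with frames $\ff_k$ and embeddings $e_k,e'_k$, linked by frame embeddings $\iota_k:\ff_k\to\ff_{k+1}$.

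Let $P_k$ and $P'_k$ be the ranges of $\tau_{e_k}$ and $\tau_{e'_k}$, and let $\sigma_k=\tau_{e'_k}\tau_{e_k}^{-1}:P_k\to P'_k$. There is a unique $E_k\subseteq P'_k$ such that
\begin{equation}\label{eq:trace}
e'_k(y)\cap P'_k=\sigma_k(e_k(y)\cap P_k)\sd E_k\qquad\text{for all points $y$ of }\ff_k .
\end{equation}
The wall $a'$ in \eqref{eq:move} lies outside the old range. So $\sigma_{k+1}$ extends $\sigma_k$, and $E_{k+1}\cap P'_k=E_k$. Therefore $\sigma=\bigcup_k\sigma_k$ is a permutation of $\Nat$. It preserves weights, and it preserves labels by (E3). Put $E=\bigcup_kE_k$.

By (E1) and (E2), the traces of elements of $\oY$ on $P_k$ are exactly the sets $e_k(y)\cap P_k$, and similarly for $\oY'$. Since $\oY$ and $\oY'$ are closed, \eqref{eq:trace} shows that $(\sigma,E)$ is a congruence.

Finally, let $y_0$ be the only point of $\ff_0$, and put $y_{k+1}=\iota_k(y_k)$. By \eqref{eq:move}, at step $k$ one of the sets $e_k(y_k)$, $e'_k(y_k)$ stays the same, and the other changes by a single wall of weight $\varepsilon_k$. So these sets converge to sets $v,v'$ with $w(v)+w'(v')\le\sum_k\varepsilon_k$. By \eqref{eq:trace}, $v'=\sigma(v)\sd E$. Hence $w'(E)\le\sum_k\varepsilon_k<\infty$.
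\end{proof}

\subsection{The curves}

\begin{thm}\label{thm:curves}
There is a Borel map $d\mapsto\bL^d$ from $\Met$ to filtered continua such that $\dim L^d=1$ and
\begin{enumerate}
\item if $M_d$ and $M_{d'}$ are isometric, then $\bL^d$ and $\bL^{d'}$ are isomorphic;
\item if $L^d$ and $L^{d'}$ are homeomorphic, then $M_d$ and $M_{d'}$ are isometric.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{First step: the construction.} Let $Z$ be the disjoint union of $2^\Nat$ and the one-point compactification $\Nat\cup\{\infty\}$ of the set of walls. Put $Z_d=\oY\sqcup(\Nat\cup\{\infty\})\subseteq Z$. We consider the following indexed family $(H_s)_{s\in\Sigma_d}$ of nonempty clopen subsets of $Z_d$, each with a \emph{tag}:
\begin{enumerate}[label=(\alph*)]
\item for each wall $i$, the set $\{i\}$, tagged by $w(i)$;
\item for each wall $i$, the sets $\{i\}\cup\{y\in\oY: i\in y\}$ and $\{i\}\cup\{y\in\oY: i\notin y\}$, with a constant tag;
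\item for each $(A,I)\in\Lambda$, the finite set of walls $A$, tagged by $I$;
\item two copies of $Z_d$, with a constant tag.
\end{enumerate}
We code the type and the tag of $s$ injectively by an integer $l(s)\ge2$. All the index sets $\Sigma_d$ are naturally subsets of one countable set $\Sigma$. Let $\Sigma\cup\{*\}$ be its one-point compactification, and fix numbers $\lambda_s\in(0,1]$ with $\lambda_s\to0$ as $s\to*$.

Let $J$ be the join of $\Sigma\cup\{*\}$ and $Z$. It consists of an \emph{edge} $[s,z]$ for each pair $(s,z)$, parametrized by $r\in[0,1]$ from $s$ to $z$. The set
\[
R_d=\{(s,z): s\in\Sigma_d,\ z\in H_s\}\cup(\{*\}\times Z_d)
\]
is compact. Let $\xi_0,\xi_1,\dots$ be the unit vectors of the cube $[0,1]^{\{0,1,\dots\}}$, and identify $J$ with $J\times\{0\}$ in the product of $J$ and this cube. We define $L^d$ as the union of
\begin{itemize}
\item the edges $[s,z]$ with $(s,z)\in R_d$;
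\item the \emph{hairs} $\{y\}\times[0,\exp(-w(y))]\,\xi_0$, for $y\in\oY$;
\item the \emph{hairs} $\{s\}\times[0,\lambda_s]\,\xi_k$, for $s\in\Sigma_d$ and $1\le k\le l(s)$.
\end{itemize}
The hair at $y$ is degenerate exactly when $y\notin\oY_{\!f}$. The set $L^d$ is compact, because $y\mapsto w(y)$ is lower semicontinuous on $2^\Nat$ and $\lambda_s\to0$.

The filtration is built in three stages. For $t\le1/3$, let $L^d_t$ consist of the points with $r\le3t$ on the edges issuing from $*$. For $1/3\le t\le2/3$, add to $L^d_{1/3}$ the points with $r\ge2-3t$ on all edges of $L^d$. For $t\ge2/3$, add to $L^d_{2/3}$ the initial fraction $3t-2$ of every hair. These sets are compact for the same reasons as $L^d$, they depend continuously on $t$, and $L^d_0=\{*\}$. Embedding the ambient space into $Q$, we obtain a filtered continuum $\bL^d$. By Fact~\ref{fact:known}(3), each $L^d_t$ is a Borel function of $d$, and hence so is $\bL^d$.

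Let $V=Z_d\cup\Sigma_d\cup\{*\}$ be the set of \emph{vertices}. It is closed and zero-dimensional. The set $L^d\setminus V$ splits into three relatively open parts, corresponding to the three items above. Each part is a subspace of the product of a zero-dimensional space and an interval, and its sections are intervals. The countable sum theorem gives $\dim L^d=1$. Moreover, the components of $L^d\setminus V$ are the open edges and the nondegenerate hairs with their base points removed.

\medskip
\noindent\emph{Second step: proof of \textup{(1)}.} By Proposition~\ref{prop:finite}, there is a congruence $(\sigma,E)$ with $w'(E)<\infty$. Define a homeomorphism $\theta:Z_d\to Z_{d'}$ by $\theta(y)=\sigma(y)\sd E$ for $y\in\oY$, by $\theta(i)=\sigma(i)$ for walls, and by $\theta(\infty)=\infty$. There is a bijection $s\mapsto s'$ of $\Sigma_d$ onto $\Sigma_{d'}$ which preserves $l$ and satisfies $\theta(H_s)=H'_{s'}$. These maps induce a homeomorphism between the unions of the edges, preserving the parameter $r$.

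We extend it linearly over every hair. On the hairs at $\Sigma_d$ the extension is continuous, because their lengths tend to zero on both sides. For the other hairs, observe that $w'(\theta y)=w(y)+\psi(y)$, where
\[
\psi(y)=w'(E\setminus\sigma(y))-w'(E\cap\sigma(y)).
\]
Since $w'(E)<\infty$, the function $\psi$ is finite and continuous on $2^\Nat$. So the extension is given there by the continuous map
\[
(y,u\,\xi_0)\mapsto(\theta y,\ \exp(-\psi(y))\,u\,\xi_0),
\]
which takes the hair at $y$ onto the hair at $\theta y$. We have obtained a homeomorphism of $L^d$ onto $L^{d'}$. It preserves the parameter on edges and fractions of hairs, so it preserves the filtration.

\medskip
\noindent\emph{Third step: proof of \textup{(2)}.} We recover the data from the topology of $L^d$. Every vertex is the centre of a simple triod in $L^d$. For points of $Z_d$ this is ensured by the sets (d), and for points of $\Sigma_d$ by $l(s)\ge2$. No other point is such a centre, since the components of $L^d\setminus V$ are intervals. So $V$ is determined by the topology.

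Among the components of $L^d\setminus V$, the edges are those with two vertices in their closure, and the hairs are those with one. The vertices with at least two hairs form $\Sigma_d$, and the number of hairs at $s$ is $l(s)$. The only accumulation point of $\Sigma_d$ is $*$. The remaining vertices form $Z_d$, and those among them which carry a hair form $\oY_{\!f}$. Lastly, $H_s$ is the set of vertices joined to $s$ by an edge.

Thus a homeomorphism of $L^d$ onto $L^{d'}$ restricts to a homeomorphism $\theta:Z_d\to Z_{d'}$ which respects the tagged families and satisfies $\theta(\oY_{\!f})=\oY'_{\!f}$. By (a), it induces a weight-preserving permutation $\sigma$ of the walls, and hence it maps $\oY$ onto $\oY'$. By (c), $\sigma$ carries $\Lambda$ to $\Lambda'$. By (b), $\theta$ maps $\{y\in\oY: i\in y\}$ onto $\{y'\in\oY':\sigma(i)\in y'\}$ or onto its complement in $\oY'$. So there is $E\subseteq\Nat$ with $\theta(y)=\sigma(y)\sd E$ for all $y\in\oY$, and $(\sigma,E)$ is a congruence. As $E=\theta(\emptyset)\in\oY'_{\!f}$, we have $w'(E)<\infty$. Proposition~\ref{prop:finite} finishes the proof.
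\end{proof}

\subsection{Consequences}

\begin{thm}\label{thm:main}
Let $(X_d,T_d)$ be the system which Theorem~\ref{thm:insert} assigns to $\bL^d$. It depends on $d\in\Met$ in a Borel way, it is minimal and uniquely ergodic of zero entropy, and $\dim X_d=1$. Moreover, the following are equivalent: $M_d$ and $M_{d'}$ are isometric; $(X_d,T_d)$ and $(X_{d'},T_{d'})$ are conjugate; $X_d$ and $X_{d'}$ are homeomorphic.
\end{thm}
\begin{proof}
The properties of the system are given by Theorems~\ref{thm:insert} and~\ref{thm:curves}. Isometry implies conjugacy by Theorem~\ref{thm:curves}(1) and Theorem~\ref{thm:insert}(3), and conjugacy implies homeomorphism. If $X_d$ and $X_{d'}$ are homeomorphic, then so are their nondegenerate components $L^d$ and $L^{d'}$. Hence $M_d$ and $M_{d'}$ are isometric by Theorem~\ref{thm:curves}(2).
\end{proof}

Together with Fact~\ref{fact:known}, this proves Theorem~\ref{thm:A}.

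\begin{cor}\label{cor:connected}
Conjugacy of minimal homeomorphisms of continua of dimension at most two is a complete orbit equivalence relation.
\end{cor}
\begin{proof}
We use the standard fact that all but countably many time-$\alpha$ maps of a minimal flow on a compact metrizable space are minimal. Choose such an $\alpha$ for the suspension flow over $(B,S)$, and let $R^d$ be the time-$\alpha$ map of the suspension flow over $(X_d,T_d)$. Its phase space is a continuum of dimension at most two. It depends on $d$ in a Borel way, since all these suspensions are subsystems of the suspension of the shift on $Q^\Int$. The map $R^d$ is minimal, because the singleton fibres over the suspension of $B$ are dense.

If $M_d$ and $M_{d'}$ are isometric, then the two flows are conjugate, and so are $R^d$ and $R^{d'}$. Conversely, let $\Phi$ conjugate $R^d$ to $R^{d'}$. The function $\chi(x,t)=\exp(2\pi it)$ is an eigenfunction of both maps, with the same eigenvalue. By minimality, $\chi\circ\Phi$ is a constant multiple of $\chi$. So $\Phi$ maps level sets of $\chi$ onto level sets of $\chi$. These are copies of $X_d$ and $X_{d'}$, and Theorem~\ref{thm:main} applies.
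\end{proof}

\section{Concluding remarks and open problems}\label{section:problems}

All the systems in Theorem~\ref{thm:main} are measurably isomorphic to the single system $(B,S)$. Their complexity lies in the components over the null set $\bigcup_jS^jF$. In particular, the proof tells the systems apart by their phase spaces, and it says nothing about minimal homeomorphisms of a given manifold. For the torus, the lower bound we know is the one from \cite{Peng}.

\begin{question}
Is there a compact manifold on which conjugacy of minimal homeomorphisms is a complete orbit equivalence relation?
\end{question}

Theorem~\ref{thm:main} is optimal as regards dimension. We do not know whether the same is true of Corollary~\ref{cor:connected}.

\begin{question}
Is conjugacy of minimal homeomorphisms of one-dimensional continua a complete orbit equivalence relation?
\end{question}

For topological orbit equivalence we have proved only a lower bound.

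\begin{question}
Is topological orbit equivalence of minimal systems Borel reducible to an orbit equivalence relation of a Polish group action?
\end{question}

\end{document}
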